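\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\jj}{\mathrm j}
\newcommand{\eps}{\varepsilon}

\title[Non-uniqueness in photoacoustic tomography]{Non-uniqueness of the sound speed and the initial source in photoacoustic tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In photoacoustic and thermoacoustic tomography one records, on a surface surrounding a body, the wave produced by an unknown initial pressure in a medium of unknown sound speed. The basic uniqueness question is whether this single measurement determines both. We show that it does not, even for smooth non-trapping speeds in $\R^3$ and infinite measurement time. We construct one nonzero, smooth, compactly supported initial pressure and an infinite-dimensional family of smooth speeds close to $1$ that all produce exactly the same data. In an interior ball, the speed can be any sufficiently small perturbation of the constant one.
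\end{abstract}

\maketitle

\section{Introduction}

Photoacoustic and thermoacoustic tomography image a body through the sound it emits after absorbing a short electromagnetic pulse. The absorbed energy creates an initial pressure $f$. This pressure travels as an acoustic wave, which is recorded on a surface enclosing the body. The standard model is
\begin{equation}\label{eq1}
\left\{\begin{array}{ll}c^{-2}(x)\partial_t^2u-\Delta u=0,&\text{in }\R_+\times\R^3,\\ u(0,x)=f(x),\quad\partial_tu(0,x)=0,&x\in\R^3,\end{array}\right.
\end{equation}
where $f$ has compact support and the sound speed $c>0$ equals $1$ outside a compact set. When $c$ is known, the recovery of $f$ is well understood \cite{SU1}. In practice $c$ is also unknown, and one would like to recover it from the same data.

Uniqueness for the pair $(c,f)$ is known under structural assumptions. Finch and Hickmann \cite{FH} treated radial speeds. Liu and Uhlmann \cite{LU} and Knox and Moradifam \cite{KM} treated unknowns that are constant, harmonic or independent of one variable. Kian and Uhlmann \cite{KU} allowed any nonzero $f$, under a local monotonicity condition on the speeds. More recent results cover certain piecewise constant speeds \cite{KL}, a prescribed relation between $f$ and $c$ \cite{M}, and one space dimension \cite{F}. On the negative side, Stefanov and Uhlmann \cite{SU3} proved that the linearized problem is unstable. This does not decide uniqueness, and the general problem is described as open in \cite{KL,M}. In this article we settle it in the negative.

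\section{Statement of the results}

Fix a bounded domain $\Omega\subset\R^3$. For $j=1,2$, let $u_j$ solve \eqref{eq1} with $c=c_j$ and $f=f_j\not\equiv0$, where $f_j$ and $c_j-1$ are supported in $\Omega$. The question is whether
\begin{equation}\label{impl}
(u_1=u_2\text{ on }\R_+\times\partial\Omega)\ \Rightarrow\ (c_1=c_2\text{ and }f_1=f_2).
\end{equation}
Our main result is the following.

\begin{Thm}\label{t1}
Let $s\in\mathbb N$ and $b>0$. There exist concentric balls $B'\Subset B\Subset\Omega$, a nonzero real function $f\in C_0^\infty(\Omega\setminus\overline B)$ and a number $b_0>0$ with the following property. For every real $q\in C_0^\infty(B')$ with $\|q\|_{C^1}\le b_0$, there is a non-trapping sound speed $c_q\in C^\infty(\R^3)$ such that
\[
c_q^{-2}=1+q\ \text{ in }B',\qquad c_q=1\ \text{ outside }B,\qquad\|c_q^{-2}-1-q\|_{C^s}\le b,
\]
and such that the solution of \eqref{eq1} with speed $c_q$ and initial pressure $f$, restricted to $\R_+\times(\R^3\setminus B)$, does not depend on $q$.
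\end{Thm}

Thus the data do not determine the speed even when the source is known. The source cannot be determined either.

\begin{cor}\label{c1}
There exist smooth non-trapping speeds $c_1\ne c_2$, with $c_j-1$ supported in $\Omega$, and nonzero functions $f_1\ne f_2$ in $C_0^\infty(\Omega)$, such that $u_1=u_2$ on $\R_+\times\partial\Omega$.
\end{cor}

Smooth non-trapping speeds have exponential local energy decay \cite{Va}, so they are admissible in the sense of \cite{KU}. Hence \eqref{impl} fails in the class considered there, and the structural hypothesis of \cite{KU} cannot simply be removed. Theorem \ref{t1} is consistent with the results of \cite{SU4} for a known source, which require $\Delta f\ne0$ where the speeds may differ. Our source is very special, and we do not claim that it is nonnegative. We also do not claim that one of the speeds can be taken constant.

Let us describe the method. For each $q$ we construct a coefficient $\rho=c_q^{-2}$ and a solution of $(\Delta+k^2\rho)U=0$ which is entire in $k$ and independent of $q$ outside the unit ball. The coefficient is built from infinitely many thin layers accumulating at the unit sphere. Each layer cancels most of the error left by the previous ones. Three facts make this possible.
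\begin{enumerate}
\item A layer oscillating at a very high spatial frequency acts on lower frequencies as a symmetric differential operator. Near a fixed rotation invariant operator, this operator can be prescribed freely.
\item The wave can be chosen so rich that such operators, applied to it, reproduce any source of the relevant growth.
\item At higher frequencies the layer creates a new error. There the wave grows so fast with $|x|$ that this error is negligible compared with the wave in the next layer.
\end{enumerate}
Using the low-frequency part of a product of fast oscillations is the basic idea of convex integration, see \cite{DS}. Accumulating layers occur in the counterexamples of Pli\'s \cite{Pl} and Boman \cite{Bo}. Our division argument follows H\"ormander's $\bar\partial$ approach to B\'ezout identities \cite{H1}. The reduction of the problem to one solution of the Helmholtz equation per frequency appears in \cite{FH,KU}.

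This article is organized as follows. In Section 3 we introduce a weight and solve the Helmholtz equation with this weight. In Section 4 we construct the exterior wave, and in Section 5 we prove its division property. Section 6 is devoted to the construction of one layer, and Section 7 to the proofs of Theorem \ref{t1} and Corollary \ref{c1}. The appendix contains an estimate for the radial equation.

\section{Preliminary properties of the Helmholtz equation}

We write $r=|x|$, $B_R=\{r<R\}$, $D_K=\{k\in\C:|k|<K\}$, $\kk=1+|k|$ and $P=\Delta+k^2$. We fix
\[
\theta=0.98,\qquad\beta=0.985,\qquad\gamma=0.99.
\]
The letter $C$ denotes large constants, independent of $k$, $x$, $q$ and of the indices $p,l,j,j_0$ introduced below.

A \emph{family} is an entire function of $k$, with values in functions of $x$, which is even in $k$ and real for real $k$. Solutions of our linear equations can be given these two symmetries by averaging, and we do so without further comment.

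If $Pv=0$ in the ball $B(x,d)$ with $d\le\kk^{-1}$, the standard interior estimates give
\begin{equation}\label{int}
|\partial^\alpha v(x)|\le\Big(\frac{C(1+|\alpha|)}d\Big)^{|\alpha|}\sup_{B(x,d)}|v|,\qquad|v(x)|\le Cd^{-3/2}\|v\|_{L^2(B(x,d))}.
\end{equation}

\begin{lem}\label{l1}
There is $T>0$ with the following property. If $\rho$ is real and smooth and $\|\rho-1\|_{C^1(B_2)}\le1/10$, there is an entire function $\mathcal G(k)$ of bounded operators on $L^2(B_2)$ such that $(\Delta+k^2\rho)\mathcal G(k)=\mathrm{Id}$ and $\|\mathcal G(k)\|\le Ce^{T\max(0,-\im k)}$.
\end{lem}

\begin{proof}
Let $\varphi$ solve $\rho\,\partial_t^2\varphi=\Delta\varphi$ in $(0,T)\times B_2$ with zero Dirichlet data and energy $e$. The multiplier $x\cdot\nabla\varphi+\varphi$ gives
\[
\frac12\iint\big((\rho+x\cdot\nabla\rho)\varphi_t^2+|\nabla\varphi|^2\big)=\int_0^T\!\!\int_{\partial B_2}|\partial_\nu\varphi|^2-\Big[\int\rho\varphi_t(x\cdot\nabla\varphi+\varphi)\Big]_0^T.
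\]
The left side is at least $Te/C$ and the bracket is at most $Ce$. So, for an absolute $T$, the boundary integral is at least $e$.

By the Hilbert uniqueness method \cite{Li}, this inequality implies that initial data in $L^2\times H^{-1}$ can be steered to rest in time $T$ by an $L^2$ Dirichlet control, depending linearly and boundedly on the data. Let $y\in C([0,T];L^2(B_2))$ be the controlled solution with data $(0,F/\rho)$. Two integrations by parts show that $\mathcal G(k)F=-\int_0^Te^{ikt}y(t)\,dt$ has the required properties.
\end{proof}

For $0\le r\le3/2$ and $|t|\le T+5+r$, define
\[
\phi(t,r)=\begin{cases}r^2,&|t|\le T,\\ r^2-(|t|-T)^2,&T\le|t|\le T+r,\\ -3(|t|-T-r),&T+r\le|t|\le T+5+r.\end{cases}
\]
This function is concave and $3$-Lipschitz in $t$, and $|\phi|\le15$. Our weight is
\[
\Phi(k,r)=\frac2\gamma|k|^\gamma+\max_t\big(|k|^\beta\phi(t,r)+t\im k\big).
\]
Computing the maximum, we find
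\begin{equation}\label{gain}
\partial_r\Phi(k,r)=\max(2r|k|^\beta,|\im k|).
\end{equation}
Choosing $|t|=T$ and $|t|=T+5+r$, we get
\begin{equation}\label{low}
\begin{aligned}
\Phi(k,r)&\ge\Phi(|k|,r)+T|\im k|,\\
\Phi(k,r)&\ge|k|^\gamma+(T+5+r)|\im k|-C.
\end{aligned}
\end{equation}
Note that $\Phi$ changes by at most $C$ when $k$ moves by $2$ or $r$ moves by $\kk^{-1}$.

\begin{lem}\label{l2}
Let $\rho$ be as in Lemma \ref{l1} and let $r\in[1/2,1]$. If $F$ is a family with $\|F(k)\|_{L^2(B_2)}\le e^{\Phi(k,r)}$, there is a family $V$ such that $(\Delta+k^2\rho)V=F$ in $B_2$ and $\|V(k)\|_{L^2(B_2)}\le C\kk^3e^{\Phi(k,r)}$.
\end{lem}

\begin{proof}
Let $\vartheta$ be a smooth function of $\im k$, equal to $0$ for $\im k\le0$ and to $1$ for $\im k\ge1$. The function $\Phi(|k|,r)=\frac2\gamma|k|^\gamma+r^2|k|^\beta$ is convex in $\log|k|$. Let $a(k')$ be its slope at $|k'|$. Put $\nu(k')=\lceil a(k')\rceil+2$ if $|k'|\ge1$ and $\nu(k')=0$ otherwise, and define
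\[
H(k)=\frac1\pi\int_\C\frac{\bar\partial\vartheta(k')F(k')}{k-k'}\Big(\frac k{k'}\Big)^{\nu(k')}dA(k').
\]
By convexity, $e^{\Phi(|k'|,r)}|k/k'|^{\nu(k')}\le C\kk^3\langle k'\rangle^{-2}e^{\Phi(|k|,r)}$. Hence $\|H(k)\|\le C\kk^3e^{\Phi(|k|,r)}$, and $\bar\partial H=F\bar\partial\vartheta$. The function
\[
V=\mathcal G(k)(\vartheta F-H)+\mathcal G(-k)\big((1-\vartheta)F+H\big)
\]
is entire and solves the equation. The bound follows from Lemma \ref{l1} and \eqref{low}.
\end{proof}

\section{Construction of the exterior wave}

Nothing in this section or the next depends on $q$.

\subsection{A free wave}
Fix a large integer $p_0$. For $p\ge p_0$ set
\[
K_p=p^{100},\quad N_p=2K_p^\gamma=2p^{99},\quad\kappa_p=K_p^\beta,\quad E_p(k)=e^{N_p/\gamma}(k/K_p)^{N_p}.
\]
We define two types of solutions of $Pv=0$, which we call the waves of \emph{generation} $p$.

\emph{Type A.} Choose $O(p^{10})$ triples $(\omega,a,\tau)\in\mathbb S^2\times\R^3\times[0,T]$, with $a\perp\omega$ and $|a|\le2$, such that every such triple with $|a|\le1$ lies within $Cp^{-2}$ of a chosen one. Put $\xi=2\kappa_p(a+i\,\omega\times a)$, so that $\xi\cdot\xi=\xi\cdot\omega=0$. We change the lengths $|a|$ one after another, by at most $p^{-2}$, so that the numbers $|\xi|^2$ of all generations are at least $1$ and differ from each other by at least $1$. The waves are
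\[
E_p(k)\,e^{-\kappa_p|a|^2}\cos\big(k(\omega\cdot x+\tau)\big)\re e^{\xi\cdot x}.
\]

\emph{Type B.} Let $\jj_l$ be the spherical Bessel function. For each $\tau\in[T,T+5]\cap(T+p^{-2}\mathbb Z)$ take the two waves
\[
E_p(k)\,e^{-3\kappa_p(\tau-T)}\,S(k)\,\jj_l(kr)\re\Big(\frac{x_1+ix_2}r\Big)^l,\qquad S(k)=\cos k\tau\ \text{ or }\ \frac{\sin k\tau}k.
\]
Each wave has its own even degree $l$. We list these waves by generation, and let each degree exceed the preceding one by an amount between $p^{12}$ and $2p^{12}$. Then $l\le Cp^{15}\le N_p$.

For $K\ge1$, let $W^K$ be the sum of all waves of the generations with $K/40\le K_p\le80K$.

\begin{lem}\label{l3}
There are families $w^0$ and $w^{(\lambda)}$, $\lambda\ge1$, of solutions of $Pv=0$ in $\R^3$ with the following properties.
\begin{enumerate}
\item[(i)] We have $w^0(0,\cdot)=1$, and $w^0(k,\cdot)\not\equiv0$ for every $k\in\C$. The spherical harmonic components of degree $l$ of $w^0$ and $w^{(\lambda)}$ are $O(k^{2l})$ at $k=0$.
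\item[(ii)] Both families are bounded by $C_R\exp(C_R|k|^\gamma+C_R|\im k|)$ on each ball $B_R$, and by $\exp(\Phi(k,r)+C\kk^\theta)$ for $r\le3/2$.
\item[(iii)] For $r\le3/2$,
\[
\begin{array}{ll}
|w^0-w^{(\lambda)}|\le Ce^{\Phi(k,r)-\lambda^\gamma/C}&\text{if }|k|\le\lambda,\\
|w^{(\lambda)}|\le Ce^{\Phi(k,r)-|k|^\gamma/C}&\text{if }|k|\ge1000\lambda,\\
|w^0-W^K|\le Ce^{\Phi(k,r)-K^\gamma/C}&\text{if }K/4\le|k|\le8K.
\end{array}
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $2a\cdot x-|a|^2\le r^2-(\omega\cdot x)^2$ and $|\jj_l(z)|\le e^{|\im z|}$. So each wave of generation $p$ is bounded by $C|E_p(k)|\exp\max_t(\kappa_p\phi(t,r)+t\im k)$. With $\varsigma=\gamma\log(|k|/K_p)$, this is at most
\[
C\exp\Big(\Phi(k,r)-\frac{N_p}\gamma(e^\varsigma-1-\varsigma)+15\big|\kappa_p-|k|^\beta\big|\Big).
\]
If $1/10<|k|/K_p<10$, the last two terms add up to at most $C\kappa_p^2/N_p\le CK_p^\theta$. Otherwise they add up to at most $C-(|k|^\gamma+K_p^\gamma)/C$.

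Next we replace each wave of type A by one that comes from a compactly supported source. Let $h=e^{-\kappa_p|a|^2}\re e^{\xi\cdot y}$. This function is harmonic on the plane $\omega\cdot y=-\tau$. On this plane take a cutoff $\chi_p$ equal to $1$ within distance $4$ of the point $-\tau\omega$ and to $0$ beyond distance $5$, with $|\partial^\alpha\chi_p|\le(CN_p)^{|\alpha|}$ for $|\alpha|\le N_p+1$ (see \cite[Theorem 1.4.2]{H2}). The modified wave is
\[
\frac{kE_p(k)}{2\pi}\int_{\omega\cdot y=-\tau}\frac{\sin k|x-y|}{|x-y|}\,\chi_p(y)h(y)\,dS(y).
\]
Let $r\le2$ and $d=|\omega\cdot x+\tau|$. Let $A(\varrho)$ be the mean of $\chi_ph$ over the circle $|y-x|=\varrho$ of the plane. The modified wave equals
\[
kE_p(k)\int_d^\infty\sin(k\varrho)A(\varrho)\,d\varrho=E_p(k)\cos(kd)h(x)+E_p(k)\int_d^\infty\cos(k\varrho)A'(\varrho)\,d\varrho.
\]
The first term is the original wave. By the mean value property, $A'$ vanishes unless $\sqrt{\varrho^2-d^2}\ge2$ and $\varrho\le T+5+r$. On this set $\sqrt{\varrho^2-d^2}$ is uniformly analytic, so $|A^{(N_p+1)}|\le(CN_p)^{N_p+1}$. We integrate by parts $N_p$ times and use $N_p/K_p=2/p$. For $p_0$ large, the second term is then at most $e^{-N_p}e^{(T+5+r)|\im k|}$. By \eqref{low}, this is at most $Ce^{\Phi(k,r)-|k|^\gamma-N_p}$.

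Define $w^0$ as the sum of
\[
\jj_0(kr)+\mu k^2\jj_2(kr)\re\big((x_1+ix_2)/r\big)^2,\qquad\mu\in[0,1],
\]
and of all waves of type B and all modified waves of type A. Define $w^{(\lambda)}$ in the same way, keeping only the generations with $K_p\le100\lambda$. Summing the above bounds gives (iii) and the second part of (ii). The first part of (ii) holds because each term of generation $p$ is at most $C_R\kk^2|E_p(k)|e^{C\kappa_p+C_R|\im k|}$ on $B_R$.

The order of vanishing in (i) holds for type B because $N_p\ge l$. It holds for type A because $|x-y|^{2\nu}$ has degree at most $\nu$ on each sphere $|x|=r$. Finally, $w^0(k,0)$ does not depend on $\mu$ and equals $1$ at $k=0$. It has countably many zeros, and at each of them $w^0(k,\cdot)\equiv0$ for at most one $\mu$. We choose $\mu$ outside this countable set.
\end{proof}

\subsection{Rotation invariant corrections}
Let $j_0$ be a large integer. For $j\ge j_0$, the $j$-th layer has the parameters
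\begin{equation}\label{par}
\begin{gathered}
\lambda=j^{1000},\qquad\eta=e^{-j^{982}},\qquad\eps=\eta^{2/5},\qquad\delta=j^{-2},\\
n=\lceil j^{981.5}\rceil,\qquad m=\lceil j^{982}/\log j\rceil,\qquad L=\lambda^{12}.
\end{gathered}
\end{equation}
We add the index $j$ to them when needed. Put $r_j=1-8\sum_{j'\ge j}\delta_{j'}$. Then $r_{j+1}=r_j+8\delta$, and we may assume $r_{j_0}>3/4$. Let
\[
\Sigma(a,b)=\{r_j+a\delta\le r\le r_j+b\delta\}.
\]
Fix a radial cutoff $\chi$, equal to $1$ on $\Sigma(2,5)$ and supported in $\Sigma(1,6)$. All cutoffs and bumps from now on are dilates of fixed Gevrey-$2$ profiles. In particular $|\partial^\alpha\chi|\le(C(1+|\alpha|)^2/\delta)^{|\alpha|}$.

On $\mathbb S^2$ we use the product of the $m$-point Gauss--Legendre rule and $2m$ equally spaced longitudes. This rule is exact in degrees less than $2m$ and is symmetric under $\omega\mapsto-\omega$. Its nodes are $(Cm^2)^{-1}$-separated, and its normalized weights lie in $[(Cm^3)^{-1},1]$ (see \cite[Chapters 6 and 15]{Sz}).

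Let $\mathcal L$ be the set of vectors $\Lambda=L(1+\nu/m)^{-1}\omega$, where $\omega$ is a node and $0\le\nu<m$. Let $a_\Lambda>0$ be the square root of the weight of $\omega$. Then $\mathcal L=-\mathcal L$ and $\#\mathcal L\le Cm^3$. Moreover, for $\Lambda,\Lambda'\in\mathcal L$,
\begin{equation}\label{sep}
|\Lambda|\ge L/2,\qquad|\Lambda+\Lambda'|\ge\lambda^9\ \text{ unless }\Lambda'=-\Lambda.
\end{equation}
For any $\Lambda\in\R^3\setminus\{0\}$ define
\[
\Gamma_\Lambda=\sum_{\nu<m}|\Lambda|^{-2\nu-2}(2i\Lambda\cdot\nabla+P)^\nu,\qquad\text{and put}\quad\Gamma=\sum_{\Lambda\in\mathcal L}a_\Lambda^2\Gamma_\Lambda.
\]
Since the rule is exact, $\Gamma$ is a real polynomial in $\Delta$ and $k^2$. In particular it commutes with rotations.

Let $\Pi_j$ be the projection on spherical harmonics of degree at most $\lambda_j^2$. We define inductively
\[
w_j=w^0+\sum_{j_0\le j'<j}z_{j'},\qquad\tilde w_j=\Pi_jw^{(\lambda_j)}+\sum_{j_0\le j'<j}z_{j'},
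\]
where $z_j$ is the solution of
\begin{equation}\label{zj}
Pz_j=-\eps^2k^4\chi\,\Gamma(\chi\tilde w_j),\qquad z_j=0\ \text{ in }B_{r_j},
\end{equation}
of degree at most $\lambda_j^2$. It is obtained by solving finitely many radial equations outwards. Each $z_j$ is a family, vanishes at $k=0$, and has components of degree $l$ that are $O(k^{2l})$. We have $Pw_j=0$ for $r>r_j-2\delta$.

\begin{lem}\label{l4}
If $j_0$ is large, then for all $j\ge j_0$,
\begin{align}
|z_j|&\le\eps_j^{1.9}\exp\big(\Phi(k,r)-|k|^{0.981}\big)&&\text{for }r\le5/4,\label{z1}\\
|z_j|&\le C_R\,\eps_j\exp(C_R|k|^\gamma+C_R|\im k|)&&\text{for }r\le R.\label{z2}
\end{align}
Moreover, for $r_j\le r\le1$ and all $\alpha$,
\begin{equation}\label{z3}
|\partial^\alpha(w_j-w^0)|\le\eps_{j_0}\big(C(1+|\alpha|)^2\kk\big)^{|\alpha|}\exp\big(\Phi(k,r)-|k|^{0.981}\big).
\end{equation}
\end{lem}

\begin{proof}
Fix a normalized spherical harmonic of degree $l\le\lambda_j^2$. Write the corresponding component of a function as $y(r)/r$, and put $Y=(y,y')$. Let $Y_0$ correspond to the regular solution of $Pv=0$. The component of $w^{(\lambda_j)}$ is $c_jY_0$ for some $c_j\in\C$. Let $c_j^*=\max_{j'\le j}|c_{j'}|$. We claim that the component $Y_j$ of $z_j$ satisfies
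\[
|Y_j|\le A_jc_j^*|Y_0|\ \text{ on }[1/2,2],\qquad A_j=\eps_j^2j^Ce^{C\kk^{1/2}}\Big(1+\sum_{j'<j}A_{j'}\Big).
\]

Assume this for $j'<j$. The component of $\tilde w_j$ is then bounded by $A|Y_0|$, with $A=c_j^*(1+\sum_{j'<j}A_{j'})$. Put $X=\lambda^2+|k|$. On intervals of length $1/X$, the function $|Y_0|$ changes by a factor at most $CX$. By \eqref{int}, the derivatives of order $|\alpha|\le2m$ of this component of $\chi\tilde w_j$ are therefore at most $X^C(Cm^2X)^{|\alpha|}A|Y_0|$.

Applying $\Gamma$ costs a factor $j^C\sum_{\nu<m}(Z+Z^2)^\nu$, where $Z=Cm^2X/L$. If $|k|\le\lambda^9$, then $Z\le1/4$. If $|k|>\lambda^9$, then $m\le|k|^{1/9}$ and the sum is at most $e^{C|k|^{1/2}}$. The claim now follows from Lemma \ref{la} in the appendix. The same lemma gives the bound on $[1/2,R]$ with an extra factor $C_R$.

Next,
\[
1+\sum_jA_j=\prod_j\big(1+\eps_j^2j^Ce^{C\kk^{1/2}}\big)\le e^{C\kk^{2/3}},
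\]
because the factors with $j>\kk^{1/6}$ have a bounded product. Summing over the spherical harmonics, we obtain for $1/2\le r\le R$
\[
|z_j(k,x)|\le C_R\,\eps_j^2j^Ce^{C\kk^{2/3}}\max_{j'\le j}\sup_{|y|=r}\big(|w^{(\lambda_{j'})}|+|\nabla w^{(\lambda_{j'})}|\big)(k,y).
\]
With Lemma \ref{l3}(ii) and \eqref{int}, this gives \eqref{z2}. It gives \eqref{z1} for $|k|\le1000\lambda_j$, since then $\kk^{0.981}\le Cj^{981}$. For larger $k$, \eqref{z1} follows from Lemma \ref{l3}(iii).

To prove \eqref{z3}, apply \eqref{int} to each $z_{j'}$, $j'<j$, with $d=\frac18\min(\delta_{j'},\kk^{-1})$. Then use $\delta_{j'}^{-|\alpha|}\eps_{j'}^{1/2}\le(1+|\alpha|)^{|\alpha|}$ and sum over $j'$.
\end{proof}

\section{A division property}

In this section we fix $j\ge j_0$ and a point $x$ with $r_j\le r=|x|\le1$. We write $w=w_j$ and $\Phi(k)=\Phi(k,r)$. All constants are uniform in $j$ and $x$. A \emph{functional} is a finite sum $\ell[v]=\sum\ell_\alpha\partial^\alpha v(x)$, with norm $\|\ell\|=\sum|\ell_\alpha|$.

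\begin{Def}
An open set $\mathcal O\subset\C$ admits \emph{division} with cost $Q$ and order $S$ if there is a linear map $g\mapsto\mathcal Rg$ with the following property. If $g$ is holomorphic on $\mathcal O$ and $|g|\le e^\Phi$, then $\mathcal Rg(k)$ is a functional of order at most $S$, holomorphic in $k\in\mathcal O$, and
\[
\mathcal Rg(k)[w(k)]=g(k),\qquad\|\mathcal Rg(k)\|\le Q.
\]
\end{Def}

\begin{lem}\label{l5}
There is $K_0$, independent of $j_0$, such that for $K\ge K_0$ the annulus $\mathcal A=\{K/4<|k|<8K\}$ admits division with cost $e^{CK^\theta}$ and order $K^{1/4}$.
\end{lem}

\begin{proof}
\textbf{Step 1: separating the waves.} Call a function on $\mathcal A$ \emph{readable} if it equals $\ell(k)[W^K(k)]$, where $\ell$ is holomorphic on $\mathcal A$, of order at most $K^{1/4}$ and of norm at most $e^{CK^{1/4}}$.

The waves of type A in $W^K$ form a sum of $J\le CK^{0.11}$ multiples of exponentials $e^{\zeta\cdot y}$, with $\zeta=\pm ik\omega+\xi$ or $\zeta=\pm ik\omega+\bar\xi$. The waves of type B have degrees at most $CK^{0.15}$, and these degrees differ by more than $J+1$.

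Let $\partial_+=\partial_1+i\partial_2$ and $\mathcal Q=\prod_\zeta(\partial_+-\zeta_1-i\zeta_2)$. This operator annihilates all waves of type A. So on the sphere through $x$, the function $\mathcal QW^K$ is a sum of spherical harmonics of degree at most $d\le CK^{0.15}$. In stereographic coordinates $u$ centred at $x$, such a sum is a polynomial of degree $2d$ divided by $(1+|u|^2)^d$. It is therefore determined by its derivatives of order at most $2d$ at $x$, with a constant $d^{Cd}$. Hence its Fourier coefficients on the equator are readable. The same holds for $\partial_+\mathcal QW^K$.

The operator $\partial_+$ raises the azimuthal number by one, and
\[
\partial_+\Big[\jj_l(kr)\Big(\frac{x_1+ix_2}r\Big)^l\Big]=-k\,\jj_{l+1}(kr)\Big(\frac{x_1+ix_2}r\Big)^{l+1}.
\]
Consider the wave of type B with degree $l$ and amplitude $A(k)=E_pe^{-3\kappa_p(\tau-T)}S(k)$. By the gaps between the degrees, the Fourier coefficient of index $l+J$ of $\mathcal QW^K$ is $\frac12(-k)^JA\,\jj_{l+J}(kr)$. In the same way $\partial_+\mathcal Q$ gives $A\,\jj_{l+J+1}(kr)$. By the recurrence $\jj_{l-1}(z)=(2l+1)\jj_l(z)/z-\jj_{l+1}(z)$, the functions $A\cos kr$ and $A\sin kr$ are readable. Combining the two choices of $S$, we see that
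\begin{equation}\label{readB}
E_p(k)\,e^{-3\kappa_p(\tau-T)}e^{\pm ik(\tau+r)}
\end{equation}
is readable. So is every derivative of order at most $J$, at $x$, of a wave of type B, since it is a combination of $A\cos kr$ and $A\sin kr$ with coefficients bounded by $K^{C(l+J)}$.

We turn to type A. Since $|\zeta|^2=|k|^2+|\xi|^2$, our choice of the numbers $|\xi|^2$ gives $|\zeta-\zeta'|\ge(CK)^{-1}$ on $\mathcal A$ for exponents of different waves. For two exponents of the same wave this bound is immediate.

Write $\zeta-\zeta'=(k-k_*)v+v'$, where $v,v'\in\C^3$ are constant and orthogonal for the Hermitian product. Either $|v'|\ge(CK)^{-1}$, or $|k-k_*||v|\ge(CK)^{-1}$ throughout $\mathcal A$. Take $\nu_{\zeta'}=\bar v'/|v'|^2$ in the first case and $\nu_{\zeta'}=\bar v/((k-k_*)|v|^2)$ in the second. This vector is holomorphic on $\mathcal A$, bounded by $CK$, and $\nu_{\zeta'}\cdot(\zeta-\zeta')=1$.

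The operator $\prod_{\zeta'\ne\zeta}\nu_{\zeta'}\cdot(\nabla-\zeta')$ preserves $e^{\zeta\cdot y}$ and annihilates the other exponentials. What it produces from the waves of type B is readable and can be subtracted. Hence
\begin{equation}\label{readA}
E_p(k)\,e^{-\kappa_p|a|^2+\xi\cdot x}e^{\pm ik(\omega\cdot x+\tau)}
\end{equation}
is readable.

Now put $e_{p,t}(k)=E_p(k)e^{\kappa_p\phi(t,r)-ikt}$ for $|t|\le T+5+r$. Up to a constant of modulus one, this function has the form \eqref{readA} or \eqref{readB}, with the following parameters:
\begin{itemize}
\item if $|t|\le T$: \eqref{readA} with $\omega\perp x$, $a=x$ and $\tau=|t|$;
\item if $T\le|t|\le T+r$: \eqref{readA} with $\omega\cdot x=|t|-T$, $a=x-(\omega\cdot x)\omega$ and $\tau=T$;
\item if $|t|\ge T+r$: \eqref{readB} with $\tau=|t|-r$.
\end{itemize}
Passing to the nearest chosen parameters multiplies $e_{p,t}$ by the exponential of a holomorphic function whose real part is $O(Kp^{-2})=O(K^\theta)$. So for each generation $p$ in $W^K$ and each $t$, there is a holomorphic functional $\ell_{p,t}$ of order at most $K^{1/4}$ with
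\[
\ell_{p,t}[W^K]=e_{p,t},\qquad\|\ell_{p,t}\|\le e^{CK^\theta}.
\]

\textbf{Step 2: division by $W^K$.} For $k'\in\overline{\mathcal A}$ let $p(k')=\lfloor|k'|^{1/100}\rfloor$. Let $t(k')$ maximize the strictly concave function $|k'|^\beta\phi(t,r)+t\im k'-t^2$. Then $t(k')$ is Lipschitz in $k'$, and
\[
|e_{p(k'),t(k')}(k)|\ge e^{\Phi(k)-CK^\theta}\qquad\text{for }|k-k'|\le1/K.
\]
Take a smooth partition of unity $\{\vartheta_a\}$ on $\overline{\mathcal A}$, subordinate to $O(K^4)$ discs of radius $1/K$ with centres $k_a$, such that $|\nabla\vartheta_a|\le CK$. Write $e_a$ and $\ell_a$ for the objects attached to $(p(k_a),t(k_a))$. If two discs meet, their values of $p$ differ by at most $1$ and their values of $t$ by at most $C/K$. Since $N_{p+1}-N_p\le CK^\theta$, we then have $|e_a/e_b|\le e^{CK^\theta}$ on all of $\mathcal A$.

Let $u_{ab}$ be the Cauchy transform over $\mathcal A$ of $g\vartheta_b\bar\partial\vartheta_a/e_a$, and set
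\[
\mathcal R_0g=\sum_a\vartheta_a\frac g{e_a}\ell_a-\sum_{a,b}u_{ab}\Big(\ell_a-\frac{e_a}{e_b}\ell_b\Big).
\]
Since $\sum\vartheta_b=1$ and $\sum\bar\partial\vartheta_a=0$, this functional is holomorphic. The terms of the second sum annihilate $W^K$, so $\mathcal R_0g[W^K]=g$. If $|g|\le e^\Phi$, then $\|\mathcal R_0g\|\le e^{CK^\theta}$.

\textbf{Step 3: division by $w$.} By Lemma \ref{l3}(iii), \eqref{int} and \eqref{z3},
\[
\big|\mathcal R_0g[w-W^K]\big|\le\exp\big(\Phi+CK^\theta-K^{0.981}/C\big)\le\tfrac12e^\Phi\quad\text{on }\mathcal A
\]
when $K$ is large. A Neumann series completes the proof.
\end{proof}

\begin{prop}\label{p1}
If $j_0$ is large, then for every $K\in\{K_0,8K_0,8^2K_0,\dots\}$ the disc $D_K$ admits division with cost $e^{CK^\theta}$ and order $CK^{1/4}$.
\end{prop}

\begin{proof}
We start with $K=K_0$. For $x_0\in\overline{B_1}$, the entire functions $\partial^\alpha w^0(\cdot,x_0)$ have no common zero, by Lemma \ref{l3}(i). So finitely many of them satisfy a B\'ezout identity $\ell[w^0]=1$ near $\overline{D_{K_0}}$. By compactness and \eqref{z3}, if $j_0$ is large then at each $x$ one of finitely many such $\ell$ satisfies $|\ell[w]-1|\le1/2$. We take $\mathcal Rg=g\ell/\ell[w]$.

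Suppose now that $D_K$ admits division $\mathcal R$ with cost $Q_K\ge1$. Choose $Q=e^{CK^\theta}$ so that $\mathcal A$ admits division $\mathcal R'$ with cost $Q$, and so that $|\ell[w]|\le Q\|\ell\|e^\Phi$ on $D_{8K}$ for all functionals of the orders involved. The second requirement follows from Lemma \ref{l3}(ii), \eqref{int} and \eqref{z3}.

Let $|g|\le e^\Phi$ on $D_{8K}$. Let $\ell^0$ be the Taylor polynomial of degree less than $\nu$ of $\mathcal Rg$. By Cauchy's estimates and the Schwarz lemma, $g'=g-\ell^0[w]$ satisfies
\[
|g'|\le(\nu+1)Q_KQ\,|k/K|^\nu e^\Phi\quad\text{on }D_{8K}.
\]
On $\mathcal A$ define $\ell^1=(k/K)^\nu\mathcal R'((K/k)^\nu g')$. Then $\ell^1[w]=g'$ and $\|\ell^1\|\le(\nu+1)Q_KQ^2|k/K|^\nu$.

Split the Laurent series as $\ell^1=\ell^++\ell^-$, where $\ell^-$ contains the negative powers, and put $e=(\nu+1)Q_KQ^22^{-\nu}$. Cauchy's formula on $|k|=K/3$ gives $\|\ell^-\|\le Ce$ for $|k|\ge K/2$. The maximum principle then gives $\|\ell^+\|\le Ce$ for $|k|\le K/2$. The remainder $g'-\ell^+[w]$ equals $\ell^-[w]$ for $|k|\ge K/2$, and both of its terms are small for $|k|\le K/2$. So it is at most $CQe\,e^\Phi$ on $D_{8K}$.

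Take the least $\nu$ with $CQe\le1/2$. The linear map $g\mapsto\ell^0+\ell^+$ then divides up to an error of relative size $1/2$. Its norm is at most $C\nu Q_KQ^28^\nu\le CQ_K^5Q^{12}$. By a Neumann series, $D_{8K}$ admits division with
\[
\log Q_{8K}\le5\log Q_K+CK^\theta.
\]
Since $5<8^\theta$, the proposition follows by induction.
\end{proof}

A layer can only realize symmetric operators, so we need the following variant.

\begin{lem}\label{l6}
Let $K$ be as in Proposition \ref{p1}. Let $g$ be holomorphic, even and real on the real axis, with $|g|\le e^\Phi$ on $D_{K+2}$. There is a symmetric bilinear form
\[
M(k)[\psi,v]=\sum_{|\alpha|,|\alpha'|\le CK^{1/4}}M_{\alpha\alpha'}(k)\,\partial^\alpha\psi(x)\,\partial^{\alpha'}v(x),
\]
holomorphic on $D_K$, even and real on the real axis, such that $\sum|M_{\alpha\alpha'}|\le e^{CK^\theta}$ and
\[
M(k)[\psi,w(k)]=g(k)\psi(x)\quad\text{for all }\psi.
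\]
\end{lem}

\begin{proof}
Let $h(k)=w(k,x)$ and
\[
H(k_1,k_2)=\frac{h(k_1)g(k_2)-g(k_1)h(k_2)}{k_1-k_2}.
\]
By Cauchy's estimates, $|H|\le\exp(\Phi(k_1)+\Phi(k_2)+CK^\theta)$ on $D_K^2$. So we may apply $\mathcal R$ to $(k_1-k)H$, first in $k_1$ and then in $k_2$, and evaluate at $k_1=k_2=k$. This gives a bilinear form $\Xi(k)$, holomorphic on $D_K$. Pairing one slot with $w(k)$ undoes the corresponding $\mathcal R$. Hence
\[
\Xi[\,\cdot\,,w]=g\,\mathcal Rh-h\,\mathcal Rg,\qquad\Xi[w,\cdot\,]=0.
\]
Write $\ell\odot\ell'=\ell\otimes\ell'+\ell'\otimes\ell$, and let $\ell_x[v]=v(x)$. The form
\[
M=(\ell_x-\mathcal Rh)\odot\mathcal Rg+\tfrac12\big(\mathcal Rh\odot\mathcal Rg+\Xi+\Xi^T\big)
\]
is symmetric. Since $(\ell_x-\mathcal Rh)[w]=0$, we get $M[\,\cdot\,,w]=g(\ell_x-\mathcal Rh)+g\,\mathcal Rh=g\,\ell_x$. Averaging makes $M$ even and real.
\end{proof}

\section{Construction of one layer}

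We call $(\rho,U,F)$ an \emph{approximate solution of stage $j$} if $\rho$ is real and smooth, $U$ and $F$ are families with values in $L^2_{loc}(\R^3)$, and
\[
\begin{gathered}
(\Delta+k^2\rho)U=k^2F\ \text{ in }\R^3,\qquad\|F(k)\|_{L^2}\le\eta_je^{\Phi(k,r_j)},\\
\rho=1,\quad F=0,\quad U=w_j\qquad\text{for }r\ge r_j.
\end{gathered}
\]

\begin{prop}\label{p2}
Let $j_0$ be large and $j\ge j_0$. Let $(\rho,U,F)$ be an approximate solution of stage $j$ with $\|\rho-1\|_{C^1}\le1/10$. Then there is an approximate solution $(\rho+\sigma,U',F')$ of stage $j+1$ such that $\sigma$ is supported in $\Sigma(1,6)$, $U'(0,\cdot)=U(0,\cdot)$, and
\[
\|\sigma\|_{C^j}\le\eta_j^{1/3},\qquad\|U'-U-z_j\|_{L^2(\R^3)}\le\eta_j^{1/3}e^{\Phi(k,1)}.
\]
\end{prop}

\begin{proof}
We use the parameters \eqref{par}, and write $w=w_j$ and $\Phi_*=\Phi(k,r_j+7\delta)$. The objects below are defined for all $k$. In Steps 1--4 we estimate them for $|k|\le\lambda$, and in Step 5 for $|k|\ge\lambda$. As $j\to\infty$,
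\begin{equation}\label{costs}
C^m+j^{Cn}+e^{C\lambda^\theta}=\eta^{-o(1)},\qquad\lambda^\theta=o(n),\qquad\lambda^{-m}\le\eta^{1000}.
\end{equation}

We say that a function has \emph{size} $a$ if it is bounded by $\eta^{a-o(1)}e^{\Phi_*}$. We call it \emph{slow} of size $a$ if its derivatives are bounded by $\eta^{a-o(1)}\lambda^{7|\alpha|}e^{\Phi_*}$ for $|\alpha|\le Cm$, for each fixed $C$. For functions independent of $k$, we omit the factor $e^{\Phi_*}$. By Lemma \ref{l3}(ii), \eqref{int} and \eqref{z3}, $w$ is slow of size $0$ on $\Sigma(0,7)$. More precisely,
\begin{equation}\label{wder}
|\partial^\alpha w|\le\lambda^{3|\alpha|}e^{\Phi_*+C\lambda^\theta}\qquad\text{there, for }|\alpha|\le Cm.
\end{equation}

A function is \emph{negligible} if it is bounded by $\lambda^C2^{-n/2}\eta\,e^{\Phi_*}$. Every function of size $a>1$ is negligible. We write $A\equiv B$ if $A-B=Pv+e$, where $v$ and $e$ are entire in $k$ and supported in $\Sigma(1,6)$, $v$ has size $4/5$, and $e$ is negligible.

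\textbf{Step 1: moving the error into the layer.} Let $V$ be given by Lemma \ref{l2}. Let $\chi_1$ be a radial cutoff equal to $1$ on $B_{r_j+3\delta}$ and to $0$ outside $B_{r_j+4\delta}$. Then
\[
(\Delta+k^2\rho)(U-k^2\chi_1V)=k^2G,\qquad G=-[\Delta,\chi_1]V.
\]
Define
\[
\sigma^0=-G(0,\cdot),\qquad g=-k^{-2}(G+\sigma^0w).
\]
Since $w(0,\cdot)=1$, $g$ is a family. The functions $G$, $\sigma^0$ and $g$ are supported in $\Sigma(3,4)$. We have $PV=0$ for $r_j<r<2$, so by \eqref{int} they are slow of size $1$. In addition,
\[
|g(k,x)|\le\eta\exp\big(\Phi(k,|x|)+C\lambda^\theta\big)\qquad\text{for }|k|\le20\lambda.
\]

\textbf{Step 2: a symmetric operator reproducing $g$.} Take $K\in[2\lambda,16\lambda]$ as in Proposition \ref{p1}. For $x\in\Sigma(3,4)$, let $M(k,x)$ be the form given by Lemma \ref{l6} for $g(\cdot,x)$. It has order $S\le C\lambda^{1/4}$ and norm at most $\eta e^{C\lambda^\theta}$. Let $M^n$ be its Taylor polynomial in $k$ of degree $n$. For $|k|\le\lambda$, the norm of $M-M^n$ is at most $2^{-n}\eta e^{C\lambda^\theta}$.

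Let $\varphi_0\ge0$ be a bump of integral $1$ supported in $B_{\lambda^{-4}}$. With $\delta_0$ the Dirac mass, put $\varphi=\delta_0-(\delta_0-\varphi_0)^{*m}$. This function is supported in $B_{m\lambda^{-4}}$ and is slow of size $0$. Averaging a function against $\varphi$ changes it by at most $(C\lambda^{-4})^m$ times the supremum of its derivatives of order $m$.

Partition $\Sigma(3,4)$ into finitely many small cells $I_\nu$, choose $x_\nu\in I_\nu$, and set
\[
\mathcal Mv=\sum_\nu|I_\nu|\sum_{\alpha,\alpha'}M^n_{\alpha\alpha'}(k,x_\nu)\,(-\partial)^\alpha\big(\varphi(\cdot-x_\nu)\,\partial^{\alpha'}v\big).
\]
Then $\mathcal M=\sum_{2s\le n}k^{2s}\mathcal M_s$. Each $\mathcal M_s$ is a real, formally symmetric operator of order at most $2S$, with slow coefficients of size $1$.

Let $|\partial^\alpha\psi|\le\lambda^{3|\alpha|}$ for $|\alpha|\le2m$. In $\int\psi\,\mathcal Mw$, we first replace $\varphi$ by $\delta_0$ and then $M^n$ by $M$. By \eqref{wder}, the error is at most $\big((C/\lambda)^m+2^{-n}\big)\eta\,e^{\Phi_*+C\lambda^\theta}$. The result is the Riemann sum $\sum|I_\nu|g(k,x_\nu)\psi(x_\nu)$. Choosing the cells small enough, we obtain, uniformly in $\psi$ and $|k|\le\lambda$,
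\begin{equation}\label{weak}
\Big|\int\psi\,(\mathcal Mw-g)\Big|\le2^{-n/2}\eta\,e^{\Phi_*}.
\end{equation}

Let $\mathcal E=-\chi_0(\lambda x)\cos(k|x|)/(4\pi|x|)$, where $\chi_0$ is a cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. Then $P\mathcal E=\delta_0-\mathcal K$, where $\mathcal K$ is smooth and supported in $B_{1/\lambda}$. For $|k|\le\lambda$ and $|\alpha|\le2m$ we have $|\partial^\alpha\mathcal K|\le\lambda^{C+3|\alpha|}$. Now
\[
\mathcal Mw-g=P\big(\mathcal E*(\mathcal Mw-g)\big)+\mathcal K*(\mathcal Mw-g).
\]
The last term is negligible by \eqref{weak}, and $\mathcal E*(\mathcal Mw-g)$ has size $1$. Thus
\begin{equation}\label{Mg}
\mathcal Mw\equiv g.
\end{equation}

\textbf{Step 3: the oscillating coefficient.} Let
\[
\Gamma_\Lambda^0=\sum_{\nu<m}|\Lambda|^{-2\nu-2}(2i\Lambda\cdot\nabla)^\nu,\qquad\mathcal B=\frac1{2\eps}\sum_s\mathcal M_s(-\Delta)^s.
\]
The operator $\mathcal B$ is real and independent of $k$. It has order at most $2n$, and slow coefficients of size $3/5$.

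We claim that each $\partial^\alpha$ with $|\alpha|\le2n$ is a combination of the $\Gamma_\Lambda^0$, $\Lambda\in\mathcal L$, with coefficients bounded by $C^mj^{Cn}$. Indeed, for $\Lambda=\omega/t$ we have
\[
\Gamma_\Lambda^0=\sum_{\nu<m}t^{\nu+2}(2i\omega\cdot\nabla)^\nu.
\]
Lagrange interpolation at the $m$ equally spaced values of $Lt\in[1,2)$ extracts $(\omega\cdot\nabla)^\nu$, with coefficients at most $C^mL^{\nu+2}$. Next, let $\mathcal Y$ be a spherical harmonic of degree $l\le\nu$ with $\nu-l$ even. The Funk--Hecke formula gives
\[
\frac1{4\pi}\int_{\mathbb S^2}\mathcal Y(\omega)(\omega\cdot y)^\nu d\omega=\frac{\nu!}{(\nu-l)!!\,(\nu+l+1)!!}\,|y|^\nu\,\mathcal Y(y/|y|).
\]
The right sides span the homogeneous polynomials of degree $\nu$, and our rule computes the left side exactly for $\nu\le2n$. This proves the claim.

By the claim and \eqref{costs}, there are slow functions $b_\Lambda$ of size $3/5$, supported in the interior of $\Sigma(2,5)$, such that
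\[
\mathcal B=\sum_{\Lambda\in\mathcal L}a_\Lambda\overline{b_\Lambda}\,\Gamma_\Lambda^0.
\]
Since $\mathcal B$ is real and $\overline{\Gamma^0_\Lambda}=\Gamma^0_{-\Lambda}$, we may take $b_{-\Lambda}=\overline{b_\Lambda}$. Define
\[
d_\Lambda=\eps a_\Lambda\chi+b_\Lambda,\qquad\sigma^1=\sum_{\Lambda\in\mathcal L}d_\Lambda e^{i\Lambda\cdot x},\qquad\sigma=\sigma^0+\sigma^1.
\]
The function $\sigma$ is real and has size $2/5$. Moreover $\|\sigma\|_{C^j}\le\eta^{2/5-o(1)}(2L)^j\le\eta^{1/3}$.

\textbf{Step 4: the new error for $|k|\le\lambda$.} For every $\Lambda\ne0$ and every function $A$,
\begin{equation}\label{osc}
P\big(e^{i\Lambda\cdot x}\Gamma_\Lambda A\big)+e^{i\Lambda\cdot x}A=e^{i\Lambda\cdot x}|\Lambda|^{-2m}(2i\Lambda\cdot\nabla+P)^mA.
\end{equation}
Suppose that $|\Lambda|\ge\lambda^9$ and that $A$ is slow of nonnegative size. Then $\Gamma_\Lambda A$ is slow of the same size, and the right side of \eqref{osc} is negligible by \eqref{costs}. Put
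\[
v_1=\sum_{\Lambda\in\mathcal L}e^{i\Lambda\cdot x}\Gamma_\Lambda(d_\Lambda w).
\]
It has size $2/5$, and $Pv_1+\sigma^1w$ is negligible.

In the product $\sigma^1v_1$, the terms with frequency $\Lambda+\Lambda'\ne0$ have slow amplitudes of size $4/5$. Their sum is $\equiv0$, by \eqref{sep} and \eqref{osc}. The remaining terms add up to
\[
\eps^2\chi\Gamma(\chi w)+\eps\sum_\Lambda a_\Lambda\big(\overline{b_\Lambda}\,\Gamma_\Lambda w+\Gamma_\Lambda(b_\Lambda w)\big)+\sum_\Lambda\overline{b_\Lambda}\,\Gamma_\Lambda(b_\Lambda w).
\]
The last sum has size $6/5$, so it is negligible.

In the middle sum, $\Gamma_\Lambda-\Gamma_\Lambda^0$ is divisible by $P$, and $Pw=0$. So this sum, with its factor $\eps$, is
\[
\equiv\eps(\mathcal B+\mathcal B^T)w=\frac12\mathcal Mw+\frac12\sum_s(-\Delta)^s\mathcal M_sw\equiv\mathcal Mw\equiv g.
\]
Here we used that $(-\Delta)^s-k^{2s}$ is divisible by $P$, and then \eqref{Mg}.

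In the first term we may replace $w$ by $\tilde w_j$. Indeed,
\[
w-\tilde w_j=(w^0-w^{(\lambda)})+(1-\Pi_j)w^{(\lambda)}.
\]
The first difference is slow of size $2$, by Lemma \ref{l3}(iii). For $l>\lambda^2\ge|k|^2$ and $r\le4$, $|\jj_l(kr)|$ is comparable to $|kr|^l/(2l+1)!!$. So the part of degree $l$ of $w^{(\lambda)}$ is at most $Cl\,2^{-l}e^{C\lambda}$ on $B_2$, and the second term is also slow of size $2$.

Altogether, there is a family $v_2$ of size $4/5$, supported in $\Sigma(1,6)$, such that
\[
e:=Pv_2+\sigma^1v_1-g-\eps^2\chi\Gamma(\chi\tilde w_j)
\]
is negligible. We define
\[
U'=U-k^2\chi_1V+z_j+k^2v_1+k^4v_2.
\]
Using \eqref{zj} and $G+\sigma^0w=-k^2g$, we find $(\Delta+k^2(\rho+\sigma))U'=k^2F'$, where
\[
F'=(Pv_1+\sigma^1w)+k^2e+k^2\sigma^0v_1+\sigma\big(z_j+k^4v_2-k^2\chi_1V\big).
\]
This is a family supported in $\Sigma(1,6)$, and $U'=w_{j+1}$ for $r\ge r_{j+1}$.

By \eqref{z1}, $z_j$ has size $0.76$. So the last two terms of $F'$ have size at least $1.16$, and $F'$ is negligible. Since $(j+1)^{982}-j^{982}=o(n)$, we conclude that
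\[
\|F'\|_{L^2}\le\eta_{j+1}e^{\Phi(k,r_{j+1})}\qquad\text{for }|k|\le\lambda.
\]
The bound on $U'-U-z_j$ for these $k$ follows from the sizes above and Lemma \ref{l2}.

\textbf{Step 5: the case $|k|\ge\lambda$.} The functions $v_1$, $v_2$ and $F'$ are obtained from $w$, $\tilde w_j$, $V$ and $z_j$ by three kinds of operations: multiplication by the coefficients above, differential operators of degree $O(m)$ in $(\nabla,k)$, and at most one convolution with $\mathcal E$ or $\mathcal K$. The function $z_j$ is not differentiated. The two kernels have $L^1$ norm at most $C|k|e^{|\im k|/\lambda}$. By \eqref{int} and Lemmas \ref{l2}, \ref{l3} and \ref{l4}, the $L^2$ norms of $F'$ and of $U'-U-z_j$ are therefore at most
\[
|k|^{Cm}\exp\big(\Phi_*+C|k|^\theta+|\im k|/\lambda\big).
\]
Put $y=|k|/\lambda\ge1$. Then $Cm\log|k|+C|k|^\theta\le Cj^{982}y^\theta$. On the other hand, \eqref{gain} gives
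\[
\Phi(k,r_{j+1})-\Phi_*\ge\frac\delta2\big(|k|^\beta+|\im k|\big)=\frac12j^{983}y^\beta+\frac\delta2|\im k|.
\]
So both norms are at most $\eta_{j+1}e^{\Phi(k,r_{j+1})}$ when $j$ is large. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t1} and Corollary \ref{c1}}

\textbf{Proof of Theorem \ref{t1}.} We work with $B'=B_{1/2}$ and $B=B_1$, and rescale at the end. Fix $j_0$ large. Let $q\in C_0^\infty(B_{1/2})$ be real, with $\|q\|_{C^1}\le b_0$. By Lemma \ref{l3}(ii) and \eqref{gain},
\[
\|qw^0\|_{L^2}\le Cb_0\,e^{\Phi(k,3/4)}.
\]
So, for $b_0$ small, $(1+q,w^0,qw^0)$ is an approximate solution of stage $j_0$.

We apply Proposition \ref{p2} repeatedly. For $j_0$ large, the bound $\|\rho-1\|_{C^1}\le1/10$ is preserved. The coefficients converge in $C^\infty$ to a function $\rho_q$, equal to $1+q$ on $B_{1/2}$ and to $1$ outside $B_1$. The norm $\|\rho_q-1-q\|_{C^s}$ is as small as we wish if $j_0$ is large. We put $c_q=\rho_q^{-1/2}$. Along the Hamiltonian flow of $|\zeta|^2-\rho_q(x)$ at energy zero, the derivative of $x\cdot\zeta$ is $2\rho_q+x\cdot\nabla\rho_q\ge1$. Hence $c_q$ is non-trapping.

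By Proposition \ref{p2} and \eqref{z2}, the approximate solutions converge to a family $U_q$ with
\[
(\Delta+k^2\rho_q)U_q=0\ \text{ in }\R^3,\qquad U_q(0,\cdot)=1,
\]
and
\begin{equation}\label{growth}
\|U_q(k)\|_{L^2(B_R)}\le C_R\exp(C_R|k|^\gamma+C_R|\im k|).
\end{equation}
For $r>1$ we have $U_q=w^0+\sum_jz_j$, which does not depend on $q$.

Choose a real, even, nonzero $\psi\in C_0^\infty((-1,1))$ in the Gevrey class of order $1/0.995$. Then $|\hat\psi(k)|\le C\exp(|\im k|-|k|^{0.995}/C)$. Define
\[
u_q(t,x)=\int_\R e^{ikt}k^2\hat\psi(k)U_q(k,x)\,dk.
\]
This function is real, even in $t$, not identically zero, and solves $\rho_q\partial_t^2u_q=\Delta u_q$. All its time derivatives are locally square integrable, so it is smooth by elliptic regularity. By \eqref{growth} and the Paley--Wiener theorem, there is $R_0$, independent of $q$ and $j_0$, such that
\begin{equation}\label{timesupp}
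u_q(t,x)=0\qquad\text{for }r\le2,\ |t|\ge R_0.
\end{equation}

We next show that $u_q(t,\cdot)$ has compact support. For $r>1$, write a component of degree $l$ of $U_q$ as $y(k,r)/r$. It is $O(k^{2l})$ at $k=0$. The radial equation has the solutions $h^\pm=e^{\pm ikr}\pi_l(\pm1/(kr))$, where $\pi_l$ is a polynomial of degree $l$ with $\pi_l(0)=1$. Their Wronskian is $W(h^+,h^-)=-2ik$. Hence
\[
k^2y=\frac{ik}2\big(W(y,h^-)\,h^+-W(y,h^+)\,h^-\big)=e^{ikr}A_+(k,r)+e^{-ikr}A_-(k,r),
\]
where the Wronskians may be evaluated at $r=2$. The vanishing of $y$ at $k=0$ cancels the poles of $h^\pm$, so $A_\pm$ are entire in $k$. By \eqref{growth} and \eqref{int},
\[
|A_\pm|\le C_{l,r}\exp(C|k|^\gamma+R_1|\im k|),
\]
with $R_1$ independent of $l$, $r$, $q$ and $j_0$. By the Paley--Wiener theorem, every component of $u_q$ vanishes for $r>|t|+R_1+1$, and therefore so does $u_q$.

For $t_0\in[0,R_0]$, the function
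\begin{equation}\label{shift}
u_q(t+t_0,x)+u_q(t-t_0,x)
\end{equation}
solves \eqref{eq1} with speed $c_q$ and initial pressure $2u_q(t_0,\cdot)\in C_0^\infty(B_{R_0+R_1+2})$. It is not identically zero, because its Fourier transform in time is a multiple of $\cos(kt_0)k^2\hat\psi(k)U_q$. So this initial pressure is nonzero. Outside $B_1$, the function \eqref{shift} does not depend on $q$.

Take $t_0=R_0$. By \eqref{timesupp}, $f=2u_q(R_0,\cdot)$ vanishes on $B_2$, so it does not depend on $q$ at all. Finally, we dilate $(t,x)$ and translate $x$ so that $B_{R_0+R_1+2}$ is mapped into $\Omega$. The dilation does not depend on $j_0$, so we can still achieve the bound $b$ by taking $j_0$ large. This completes the proof.\qed

\medskip
\textbf{Proof of Corollary \ref{c1}.} Take two different functions $q_1,q_2$ as above, so that $c_{q_1}\ne c_{q_2}$. Suppose that $u_{q_1}(t_0,\cdot)=u_{q_2}(t_0,\cdot)$ for all $t_0\in[0,R_0]$. By evenness and \eqref{timesupp}, we then have $u_{q_1}=u_{q_2}$, and so $U_{q_1}=U_{q_2}$. Subtracting the two equations gives $(q_1-q_2)U_{q_1}=0$ in $B_{1/2}$ for all $k$. This contradicts $U_{q_1}(0,\cdot)=1$.

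Hence, for some $t_0\in[0,R_0]$, the two solutions \eqref{shift} have different nonzero initial pressures. They agree outside $B_1$, and the same rescaling completes the proof.\qed

\section{Appendix}

We prove the estimate used in Lemma \ref{l4}. It says that, up to a polynomial factor, no solution of the radial equation grows outwards faster than the regular one.

\begin{lem}\label{la}
Let $k\in\C$, $l\ge0$, $R\ge1$ and $X=\kk+l$. Let $y_0\not\equiv0$ be the solution of $y''=(l(l+1)r^{-2}-k^2)y$ that is regular at $r=0$, and put $Y_0=(y_0,y_0')$. Suppose that
\[
y''=(l(l+1)r^{-2}-k^2)y+S\ \text{ on }[1/2,R],\qquad y(1/2)=y'(1/2)=0,
\]
with $|S|\le A|Y_0|$. Then $Y=(y,y')$ satisfies $|Y|\le C_RX^CA|Y_0|$ on $[1/2,R]$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{mono}
|Y_0(r')|\le C_RX^4|Y_0(r)|\qquad\text{for }1/2\le r'\le r\le R.
\end{equation}
Let $v$ be $y_0/r$ times a normalized spherical harmonic of degree $l$, so that $Pv=0$. One of the two kernels $-e^{\pm ik|x|}/(4\pi|x|)$ is bounded in modulus by $1/(4\pi|x|)$. Convolving it with $\mathbf 1_{B_r}\bar v$ gives a function $v'$ with
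\[
Pv'=\bar v\ \text{ in }B_r,\qquad\|v'\|_{H^2(B_r)}\le C_R\kk^2\|v\|_{L^2(B_r)}.
\]
Green's formula for $v$ and $v'$ in $B_r$ now gives $\|v\|_{L^2(B_r)}\le C_R\kk^2|Y_0(r)|$. The differential equation gives $|Y_0(r')|\le CX^2\|y_0\|_{L^2(r'-1/(4X),\,r')}$. This proves \eqref{mono}.

Write $Y=aY_0+Y^\perp$, with $Y^\perp$ orthogonal to $Y_0$ in $\C^2$. Let $b=y_0y'-y_0'y$. Then $|Y^\perp|=|b|/|Y_0|$ and $b'=y_0S$. By \eqref{mono}, $|b|\le C_RX^8A|Y_0|^2$. Differentiating $\langle Y^\perp,Y_0\rangle=0$, we get
\[
|a'|\le\frac{|S|}{|Y_0|}+CX^2\frac{|b|}{|Y_0|^2}\le C_RX^{10}A.
\]
Since $a(1/2)=0$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} {\sc J. Boman}, {\em An example of non-uniqueness for a generalized Radon transform}, J. Anal. Math., \textbf{61} (1993), 395--401.

\bibitem{DS} {\sc C. De Lellis and L. Sz\'ekelyhidi Jr.}, {\em Dissipative continuous Euler flows}, Invent. Math., \textbf{193} (2013), 377--407.

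\bibitem{F} {\sc A. Feizmohammadi}, {\em Reconstruction of 1-D evolution equations and their initial data from one passive measurement}, arXiv:2501.10590.

\bibitem{FH} {\sc D. Finch and K. Hickmann}, {\em Transmission eigenvalues and thermoacoustic tomography}, Inverse Problems, \textbf{29} (2013), 104016.

\bibitem{H1} {\sc L. H\"ormander}, {\em Generators for some rings of analytic functions}, Bull. Amer. Math. Soc., \textbf{73} (1967), 943--949.

\bibitem{H2} {\sc L. H\"ormander}, {\em The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, Berlin, 1990.

\bibitem{KL} {\sc Y. Kian and H. Liu}, {\em Uniqueness and stability in determining the wave equation from a single passive boundary measurement}, Comm. Partial Differential Equations, \textbf{51} (2026); arXiv:2507.10012.

\bibitem{KU} {\sc Y. Kian and G. Uhlmann}, {\em Determination of the sound speed and an initial source in photoacoustic tomography}, Trans. Amer. Math. Soc., \textbf{378} (2025).

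\bibitem{KM} {\sc C. Knox and A. Moradifam}, {\em Determining both the source of a wave and its speed in a medium from boundary measurements}, Inverse Problems, \textbf{36} (2020), 025002.

\bibitem{Li} {\sc J.-L. Lions}, {\em Exact controllability, stabilization and perturbations for distributed systems}, SIAM Rev., \textbf{30} (1988), 1--68.

\bibitem{LU} {\sc H. Liu and G. Uhlmann}, {\em Determining both sound speed and internal source in thermo- and photo-acoustic tomography}, Inverse Problems, \textbf{31} (2015), 105005.

\bibitem{M} {\sc A. Moradifam}, {\em Simultaneous recovery of the initial source and sound speed for the wave equation under a constitutive constraint}, arXiv:2607.19799.

\bibitem{Pl} {\sc A. Pli\'s}, {\em A smooth linear elliptic differential equation without any solution in a sphere}, Comm. Pure Appl. Math., \textbf{14} (1961), 599--617.

\bibitem{SU1} {\sc P. Stefanov and G. Uhlmann}, {\em Thermoacoustic tomography with variable sound speed}, Inverse Problems, \textbf{25} (2009), 075011.

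\bibitem{SU3} {\sc P. Stefanov and G. Uhlmann}, {\em Instability of the linearized problem in multiwave tomography of recovery both the source and the speed}, Inverse Probl. Imaging, \textbf{7} (2013), 1367--1377.

\bibitem{SU4} {\sc P. Stefanov and G. Uhlmann}, {\em Recovery of a source term or a speed with one measurement and applications}, Trans. Amer. Math. Soc., \textbf{365} (2013), 5737--5758.

\bibitem{Sz} {\sc G. Szeg\H{o}}, {\em Orthogonal Polynomials}, 4th ed., American Mathematical Society, Providence, 1975.

\bibitem{Va} {\sc B. R. Vainberg}, {\em Asymptotic Methods in Equations of Mathematical Physics}, Gordon and Breach, New York, 1988.

\end{thebibliography}
\end{document}
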